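\documentclass[leqno,english]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\En{\mathcal E}
\def\K{\mathcal K}
\def\Q{\mathcal Q}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for critical NLS on bounded domains]{On the mass density
at blow-up time for the critical nonlinear Schr\"odinger equation on
bounded domains}
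\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mass quantization conjecture of Merle and Rapha\"el for the
focusing mass-critical Schr\"odinger equation on any smooth bounded
domain, with Dirichlet condition, in any dimension. At blow-up time, a
finite energy solution converges strongly in $L^2$ away from finitely
many points of the closed domain, each of which receives at least the
mass of the ground state. The mass density is H\"older continuous in
Kantorovich distance up to blow-up time, with the optimal exponent
$1/2$. The recent proof of the conjecture in the whole space uses
Strichartz estimates which fail near a convex boundary. Ours relies on a
virial inequality whose weight is selected by the density itself,
through a minimization problem at each scale.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}

We study the focusing mass-critical Schr\"odinger equation
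\begin{equation}\label{eq:NLS}
  i\partial_t u+\frac12\Delta u=-|u|^{4/d}u,\quad x\in\Omega
  \quad ;\quad u_{\mid\partial\Omega}=0,
\end{equation}
where $\Omega$ is a smooth bounded domain of $\R^d$, $d\ge1$, or a flat
torus. Throughout, $q=2+4/d$. The mass and the energy are
\[
  M=\|u(t)\|_{L^2}^2,\qquad
  \En(u(t))=\frac12\|\nabla u(t)\|_{L^2}^2-\frac{d}{d+2}\|u(t)\|_{L^q}^q .
\]
We denote by $Q\in H^1(\R^d)$ the positive radial solution of
$-\frac12\Delta Q+Q=Q^{1+4/d}$, and set $M_Q=\|Q\|_{L^2}^2$. Our goal is
to describe the density $\rho(t)=|u(t)|^2$ as $t$ approaches a finite
blow-up time $T$, with no restriction on the size of $u$.

\subsubsection{The whole space}
On $\R^d$, solutions with $M<M_Q$ are global \cite{We83}, and blow-up
comes with the concentration of a mass at least $M_Q$ around a moving
point, see e.g.\ \cite{MT90,Na99}. Merle and Rapha\"el \cite{MR05}
conjectured that every $H^1$ solution blowing up at time $T$ satisfies
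\begin{equation}\label{eq:MR}
  |u(t)|^2\rightharpoonup |u^*|^2+\sum_{j=1}^J m_j\delta_{x_j}
  \quad\text{as }t\to T,\qquad m_j\ge M_Q,\quad u^*\in L^2,
\end{equation}
with $u(t)\to u^*$ in $L^2$ away from the points $x_j$. They established
this for masses slightly above $M_Q$. Kwak and Kwon \cite{KK26} treated
radial solutions for $d\ge2$, and Zhang \cite{Zh26} has recently proved
the conjecture on $\R^d$ in full.

The main difficulty is that, for $d\ge 2$, the weight $|x|^2$ of the
virial identity cannot be truncated isotropically. The nonlinear error
caused by the truncation is then not controlled by the kinetic term at
fixed time. In \cite{Zh26}, and in the work of Liu \cite{Liu26} on
negative energy solutions, this error is estimated after integration in
time, by scale invariant Strichartz estimates. The proof in \cite{Zh26}
also uses local smoothing, and Dodson's theorem \cite{Do15} for the
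bound $m_j\ge M_Q$.

\subsubsection{Bounded domains}
Kavian \cite{Ka87} proved that blow-up occurs in star-shaped domains.
Solutions concentrating the mass $M_Q$ at prescribed interior points
were constructed in \cite{BGT03,Go11}, and the log-log regime was
obtained in \cite{PR07}. Banica \cite{Ba04} studied solutions of mass
$M_Q$ in plane domains, including possible concentration at the
boundary. For general solutions, even the existence of a weak limit of
$\rho(t)$ does not seem to be known.

The Euclidean tools are not available near $\partial\Omega$. Because of
whispering gallery modes, scale invariant Strichartz estimates fail
along a strictly convex boundary, even on time intervals of length $1/N$
at frequency $N$, see \cite{BGT03,Iv10}. Small mass is therefore not a
perturbative regime there. Besides, the virial identity contains a
boundary term which neither the mass nor the energy controls.

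\subsection{Main results}

\begin{definition}\label{def:sol}
Let $0<T<\infty$ and $E\ge0$. A solution on $[0,T)$ with energy at most
$E$ is a nonzero function $u\in C([0,T);H^1_0(\Omega))$ which satisfies
\eqref{eq:NLS} in the sense of distributions, with
$|u|^{4/d}u\in L^1_{\rm loc}([0,T);L^2(\Omega))$ and $\En(u(t))\le E$
for all $t$.
\end{definition}

For $d\le4$, the condition on $|u|^{4/d}u$ is automatic by Sobolev
embedding. Since $u\in C^1([0,T);H^{-1})$, its mass $M$ is constant. We
do not use any well-posedness theory on $\Omega$. For two nonnegative
measures of equal mass, the Kantorovich distance is
\[
  W_1(\mu_1,\mu_2)=\sup\Big\{\int f\,\dd(\mu_1-\mu_2)\ :\
  f\text{ is $1$-Lipschitz}\Big\}.
\]
Our first result is a modulus of continuity which does not involve the
$H^1$ norm.

\begin{theorem}[Uniform continuity of the density]\label{theo:W1}
Let $u$ be a solution on $[0,T)$, with mass $M$ and energy at most $E$.
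There exists $C=C(\Omega,M,E,T)$ such that
\[
  W_1\big(\rho(t),\rho(t')\big)\le C|t-t'|^{1/2},\qquad t,t'\in[0,T).
\]
\end{theorem}

In particular, $\rho(t)$ has a limit as $t\to T$. The second result
identifies it.

\begin{theorem}[Mass quantization]\label{theo:MR}
Let $u$ be as in Theorem~\ref{theo:W1}, and suppose that
$\|\nabla u(t)\|_{L^2}$ is unbounded on $[0,T)$. There exist
$u^*\in L^2(\Omega)$, distinct points
$x_1,\dots,x_J\in\overline\Omega$ with $1\le J\le M/M_Q$, and masses
$m_j\ge M_Q$, such that
\begin{equation}\label{eq:rate}
  W_1\Big(\rho(t),\ |u^*|^2+\sum_{j=1}^Jm_j\delta_{x_j}\Big)
  \le C\sqrt{T-t}.
\end{equation}
Moreover, for every $R>0$, setting
$\Omega_R=\Omega\setminus\bigcup_jB(x_j,R)$,
\[
  \lim_{t\to T}\|u(t)-u^*\|_{L^2(\Omega_R)}=0,\qquad
  \limsup_{\tau\to0}\int_{T-2\tau}^{T-\tau}
  \|\nabla u(t)\|_{L^2(\Omega_R)}^2\,\dd t<\infty .
\]
\end{theorem}

\begin{remark}[Optimality]
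The value $m_j=M_Q$ is attained by the solutions of \cite{BGT03,Go11}.
For the exponent, test \eqref{eq:rate} with $(R-|x-x_1|)_+$. H\"older
and Gagliardo--Nirenberg inequalities give
$\int_{B(x_1,R)}\rho(t)\le C(R\|u(t)\|_{H^1})^{4/q}$, so the left hand
side of \eqref{eq:rate} is at least $c/\|u(t)\|_{H^1}$. For the log-log
solutions of \cite{PR07}, this is of order
$\sqrt{(T-t)/\ln|\ln(T-t)|}$. Hence $1/2$ cannot be replaced by a larger
exponent.
\end{remark}

\begin{remark}
On a torus, \eqref{eq:MR} might also be obtained by adapting
\cite{Zh26}. The new features are the presence of a boundary and the
estimates at the parabolic scale. We do not decide whether some $x_j$
can actually lie on $\partial\Omega$. As in the original conjecture,
$m_j$ is not claimed to be a multiple of $M_Q$.
\end{remark}

Theorem~\ref{theo:W1} is an analogue of von Zeipel's theorem on the
convergence of positions at a singularity of the $N$-body problem. Our
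virial weight is modeled on the convex function of Graf \cite{Gr90}
(see also \cite{DG97}), which is obtained by optimizing over cluster
decompositions. Here the clusters are chosen by the density, and we add
up such weights over a geometric sequence of scales. The anisotropic
error made at one scale is absorbed by the kinetic term of the next one.
This yields an inequality at fixed time, with no dispersive estimate on
$\Omega$.

\subsection{Content of the article}
Section~\ref{sec:prelim} gathers classical tools. The weight is
constructed in Section~\ref{sec:G}, and Theorem~\ref{theo:W1} is deduced
in Section~\ref{sec:W1}. In Section~\ref{sec:MR}, we show that
compactness holds near every point which receives less than the mass of
the ground state, and this gives Theorem~\ref{theo:MR}.

\section{Preliminary estimates}\label{sec:prelim}

We work on a flat torus $\T$. Either $\Omega=\T$, or $\Omega$ is a
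bounded domain placed isometrically in a large torus, and functions are
extended by zero. Functions and sets on $\T$ are identified with their
periodic lifts to $\R^d$. We fix a small $r_*\in(0,1]$, depending only
on $\Omega$, such that balls of radius $100r_*$ are embedded in $\T$. We
denote by $\nu$ the outer normal to $\Omega$, by $|\nabla^2\varphi|$ the
operator norm of the Hessian, and by $C_d$ constants depending only on
$d$. We write
\[
  \rho(B)=\int_B\rho,\qquad
  \delta^2_\tau g(t)=g(t+\tau)+g(t-\tau)-2g(t).
\]

\subsection{Some technical tools}

The sharp Gagliardo--Nirenberg inequality \cite{We83} reads
\begin{equation}\label{eq:Wein}
  2\En(v)\ge\Big(1-\big(\|v\|_{L^2}^2/M_Q\big)^{2/d}\Big)
  \|\nabla v\|_{L^2}^2,\qquad v\in H^1(\R^d).
\end{equation}
We also need a version in which only the local mass appears.

\begin{lemma}\label{lem:GN}
There exists $C_0=C_0(d)$ with the following property. Let
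$v\in H^1(\T)$, let $X\subset\T$ be measurable, and let
$\ell:\T\to(0,r_*]$ be $1$-Lipschitz. If
$\int_{B(x,\ell(x))}|v|^2\le m$ for all $x\in X$, then
\[
  \int_X|v|^q\le C_0m^{2/d}\int_{X^+}
  \big(|\nabla v|^2+\ell^{-2}|v|^2\big),\qquad
  X^+=\bigcup_{x\in X}B(x,\ell(x)).
\]
\end{lemma}

\begin{proof}
On a ball $B$ of radius $\sigma$, we have
\[
\int_B|v|^q\le C_d\Big(\int_B|v|^2\Big)^{2/d}
\int_B\big(|\nabla v|^2+\sigma^{-2}|v|^2\big).
\]
Sum this over a Besicovitch subcover of $X$, and note that
$\ell\le2\ell(x)$ on $B(x,\ell(x))$.
\end{proof}

The next statement is Schwarz's criterion for concavity.

\begin{lemma}\label{lem:Schwarz}
Let $g,k$ be continuous on an interval $I$, with
$\limsup_{\tau\to0}\tau^{-2}\delta_\tau^2g(t)\le k(t)$ at every interior
point. If $[t-\tau,t+\tau]\subset I$, then
\[
  \delta^2_\tau g(t)\le\int_{-\tau}^\tau(\tau-|s|)\,k(t+s)\,\dd s .
\]
\end{lemma}

\begin{proof}
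Let $k_2''=k$ and $\eps>0$. The sum of $g-k_2-\eps t^2$ and an affine
function has no interior local minimum. So $g-k_2-\eps t^2$ is concave,
and we let $\eps\to0$.
\end{proof}

\subsection{The virial inequality}

For real-valued $\varphi\in C^\infty(\T)$ and $v\in H^1(\T)$, set
\[
  V_\varphi(v)=\int\nabla^2\varphi(\nabla v,\nabla\bar v)
  -\frac14\int\Delta^2\varphi\,|v|^2
  -\frac2{d+2}\int\Delta\varphi\,|v|^q .
\]
The following computation is classical \cite{Ka87}. We check that it
holds at the regularity of Definition~\ref{def:sol}.

\begin{lemma}\label{lem:virial}
Let $u$ be a solution on $[0,T)$, and suppose that
$\partial_\nu\varphi\ge0$ on $\partial\Omega$. If
$[t-\tau,t+\tau]\subset[0,T)$, then
\[
  \delta_\tau^2\Big(\int\varphi\rho\Big)(t)\le
  \int_{-\tau}^\tau(\tau-|s|)\,V_\varphi(u(t+s))\,\dd s .
\]
\end{lemma}

\begin{proof}
Let $F=-|u|^{4/d}u$. Using the Dirichlet heat semigroup, set
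$u_\eps=e^{\eps\Delta}u$ and $F_\eps=e^{\eps\Delta}F$. These functions
are smooth on $\overline\Omega$, vanish on $\partial\Omega$, and
$i\partial_tu_\eps+\frac12\Delta u_\eps=F_\eps$. With
$J_\eps=\IM\int\bar u_\eps\nabla\varphi\cdot\nabla u_\eps$, integrations
by parts give
\begin{align*}
  \frac{\dd}{\dd t}\int\varphi|u_\eps|^2
  &=J_\eps+2\IM\int\varphi\,\bar u_\eps F_\eps,\\
  \frac{\dd J_\eps}{\dd t}
  &=\int\nabla^2\varphi(\nabla u_\eps,\nabla\bar u_\eps)
  -\frac14\int\Delta^2\varphi\,|u_\eps|^2
  -\frac12\int_{\partial\Omega}\partial_\nu\varphi\,|\partial_\nu u_\eps|^2\\
  &\quad+\RE\int\bar F_\eps
  \big(2\nabla\varphi\cdot\nabla u_\eps+\Delta\varphi\,u_\eps\big).
\end{align*}
We discard the boundary term, which is nonpositive, and let $\eps\to0$.
Locally in time, $u_\eps\to u$ in $C_tH^1_0$ and $F_\eps\to F$ in
$L^1_tL^2$. We have $\IM(\bar uF)=0$. When $F(t)\in L^2$, the function
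$|u(t)|^q$ belongs to $W^{1,1}(\T)$, and
\[
  \RE\int\bar F\big(2\nabla\varphi\cdot\nabla u+\Delta\varphi\,u\big)
  =-\Big(1-\frac2q\Big)\int\Delta\varphi\,|u|^q .
\]
Thus $(\int\varphi\rho)''\le V_\varphi(u)$ in the sense of
distributions, and the right hand side is continuous in time.
\end{proof}

\subsection{The Cauchy problem in the whole space}

We use the following standard facts, see \cite[Chapter~4]{Caz03}.

\begin{proposition}\label{prop:cauchy}
For $U_0\in H^1(\R^d)$, equation \eqref{eq:NLS} on $\R^d$ has a unique
maximal solution $U\in C_tH^1$ with $U(t_0)=U_0$. It conserves mass and
energy, and it is global if it is bounded in $H^1$. Any solution which
is weakly continuous in $L^2$, belongs to $L^q([t_0,t_1]\times\R^d)$ and
equals $U_0$ at time $t_0$ coincides with $U$ on their common interval.
\end{proposition}

\section{A virial weight adapted to the density}\label{sec:G}

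No evolution is involved in this section. Fix $\kappa=\kappa(d)>0$ with
$C_0\kappa^{2/d}\le1/16$, and let $\eta=\kappa/10$. For $v\in H^1(\T)$
and $\rho=|v|^2$, define
\[
  D_r(v)=\int_\T\min\Big\{1,\Big(2-\frac{\rho(B(x,r))}{\eta}\Big)_+\Big\}
  |\nabla v(x)|^2\,\dd x .
\]
This quantity is continuous on $H^1(\T)$. It controls the kinetic energy
in the region where $\rho(B(x,r))\le\eta$. Let $\mathcal P_M$ be the set
of nonnegative functions in $L^1(\T)$ with integral $M$.

\begin{proposition}\label{prop:G}
Let $M>0$. There exist $c,C>0$, depending only on $d$ and $M$, such that
the following holds. Let $0<r\le r_*$, and let $\Phi\in C^\infty(\T)$
satisfy
\begin{equation}\label{eq:Phi}
  |\nabla\Phi|\le8r,\qquad|\nabla^2\Phi|\le1/2 .
\end{equation}
There is an $L^1$-continuous functional $G$ on $\mathcal P_M$ such that
\begin{equation}\label{eq:Gclose}
  \Big|G(\rho)-\int\Phi\rho\Big|\le Cr^2,\qquad\rho\in\mathcal P_M .
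\end{equation}
Moreover, for each $v\in H^1(\T)$ with $\rho=|v|^2\in\mathcal P_M$,
there exists $\varphi\in C^\infty(\T)$ such that
\begin{align}
  &G(\rho')\le G(\rho)+\int\varphi\,(\rho'-\rho)
  \quad\text{for all }\rho'\in\mathcal P_M,\label{eq:touch}\\
  &|\nabla\varphi-\nabla\Phi|\le6r,\label{eq:grad}\\
  &V_\varphi(v)\le4\max(\En(v),0)+Cr^{-2}-cD_r(v).\label{eq:static}
\end{align}
\end{proposition}

The proof uses two small parameters $\theta\le1/8$ and
$\delta\le\theta/4$, which are chosen in Section~\ref{sec:sum}, and the
scales
\[
  r_j=\theta^jr,\qquad\eps_j=\delta r_j,\qquad j\ge0 .
\]

\subsection{Piecewise quadratic functions}

Let $Z_j$ be a maximal $r_j$-separated subset of $\T$. Every point lies
within distance $r_j$ of $Z_j$. At each level $j$ we define a finite
family of periodic functions $\psi_a$, with costs $c_a\ge0$. Each
$\psi_a$ is a minimum of polynomials, which we call its pieces. A piece
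is active at $x$ if it attains the minimum at $x$.

At level $j=0$, the family has one element, with $c_a=0$:
\[
  \psi_a=\min_{z\in Z_0}P_z,\qquad
  P_z(x)=\Phi(z)+\nabla\Phi(z)\cdot(x-z)+\frac12|x-z|^2 .
\]
By \eqref{eq:Phi},
$\frac14|x-z|^2\le P_z(x)-\Phi(x)\le\frac34|x-z|^2$. So if $P_z$ is
active at $x$, then $|x-z|\le2r$, and
\begin{equation}\label{eq:level0}
  0\le\psi_a(x)-\Phi(x)\le r^2,\qquad
  |\nabla P_z(x)-\nabla\Phi(x)|\le3r .
\end{equation}
We also have $|\nabla P_z-\nabla P_{z'}|\ge|z-z'|/2$.

At level $j\ge1$, the family is indexed by the subsets $a$ of
$Z_j\subset\T$:
\[
  \psi_a=\min\Big(0,\min_{z\in a}P_z\Big),\qquad
  P_z(x)=\frac12\big(|x-z|^2-9r_j^2\big),\qquad
  c_a=\kappa r_j^2\,\#a .
\]
Here the zero function counts as a piece, and $|\nabla\psi_a|\le 3r_j$.

At every level, the following two properties hold:
\begin{itemize}
\item[(P1)] The gradient of an active piece has norm at most $11r_j$.
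\item[(P2)] The gradients of two pieces which are active at the same
point differ by at least $r_j/2$ at this point.
\end{itemize}
Let $\Gamma_a$ be the closed set where at least two pieces are active,
and let
\[
  \Psi_a(x)=\frac12|x|^2-\psi_a(x).
\]
This function is convex, being a maximum of convex functions. Outside
$\Gamma_a$, its Hessian is the identity where the zero piece is active,
and vanishes elsewhere. All the sets $\Gamma_a$ of a given level are
contained in one set $\Gamma$, whose intersection with any ball of
radius $3r_j$ is covered by at most $C_d$ spheres and hyperplanes. By
(P1), we have, as measures,
\begin{equation}\label{eq:lap}
  0\le\Delta\Psi_a\le\mathfrak m:=d\,\dd x+22r_j\mathcal H^{d-1}_{\mid\Gamma},
  \qquad\mathfrak m(B(x,3r_j))\le C_dr_j^d .
\end{equation}

\subsection{Minimization at one scale}

Let $\zeta\ge0$ be a smooth even function supported in the unit ball,
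with integral one, and let $\zeta_j=\eps_j^{-d}\zeta(\cdot/\eps_j)$. Set
$L=11M$ and $B_j=B(0,r_j)\subset\R^d$. For $\rho\in\mathcal P_M$, define
$\tilde\rho=\rho*\zeta_j$ and
\begin{align*}
  F_a(h)&=\int_\T\psi_a(x+h)\tilde\rho(x)\,\dd x+c_a,\qquad h\in\R^d,\\
  G_j(\rho)&=\frac1{|B_j|}\int_{B_j}
  \min_{a,h}\Big(F_a(h)+\frac L2|h-p|^2\Big)\dd p .
\end{align*}
The optimization in $h$ keeps $\Gamma_a-h$ away from concentrations of
mass. The average in $p$ spreads out the singular part of
$\nabla^2\Psi_a$.

The functions $F_a$ are smooth, with $|\nabla F_a|\le Lr_j$ and
$\nabla^2F_a\le M\,\mathrm{Id}$. We fix a Borel selection $(a(p),h(p))$
of minimizers. Since $\nabla F_a(h)=L(p-h)$ at a minimizer, we have
$|h(p)-p|\le r_j$ and $|h(p)|\le2r_j$. Set
\[
  \varphi_j(x)=\frac1{|B_j|}\int_{B_j}
  (\psi_{a(p)}*\zeta_j)(x+h(p))\,\dd p,\qquad
  A_j=\mathrm{Id}-\nabla^2\varphi_j .
\]
The functional $G_j$ is Lipschitz continuous for the $L^1$ norm,
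uniformly in $j$. Using $(a(p),h(p))$ as a competitor for another
density $\rho'$, we get
\begin{equation}\label{eq:touchj}
  G_j(\rho')\le G_j(\rho)+\int\varphi_j(\rho'-\rho).
\end{equation}
From \eqref{eq:Phi}, \eqref{eq:level0} and the bounds on $h(p)$,
\begin{equation}\label{eq:G0}
  \Big|G_0(\rho)-\int\Phi\rho\Big|\le C_dMr^2,\qquad
  |\nabla\varphi_0-\nabla\Phi|\le5r .
\end{equation}
For $j\ge1$, comparing with $a=\emptyset$ and $h=p$ for the upper bound,
\begin{equation}\label{eq:Gj}
  -5Mr_j^2\le G_j(\rho)\le0,\qquad|\nabla\varphi_j|\le3r_j .
\end{equation}

Let $Y_j$ be the closure of $\bigcup_{p\in B_j}(\Gamma_{a(p)}-h(p))$,
and let
\[
  N_j^k=\{x:\dist(x,Y_j)\le k\eps_j\},\qquad k=1,2,3 .
\]
For $x\notin N_j^1$, let $\omega_j(x)\in[0,1]$ be the proportion of
those $p\in B_j$ for which the zero piece of $\psi_{a(p)}$ is active at
$x+h(p)$. On $N_j^1$ we set $\omega_j=0$. Note that $\omega_0\equiv0$.

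\begin{lemma}\label{lem:scale}
There exists $K=K(M)\ge1$, independent of $\theta$ and $\delta$, such
that the following holds for all $j\ge0$.
\begin{enumerate}
\item[(i)] $A_j\ge0$, $\tr A_j\le C_d$ and
$|\Delta\tr A_j|\le C_d\eps_j^{-2}$. Outside $N_j^1$, the function
$\omega_j$ is locally constant and $A_j=\omega_j\mathrm{Id}$.
\item[(ii)] If $x\in Y_j$ and $\sigma\ge\eps_j$, then
$\rho(B(x,\sigma))\le K\sigma/r_j$.
\item[(iii)] If $\omega_j(x)>0$, then $\rho(B(x,r_j/4))\le\kappa$.
\item[(iv)] If $j\ge1$ and $\rho(B(x,8r_j))\le\kappa/5$, then
$\dist(x,Y_j)\ge r_j$, $\omega_j(x)=1$ and $\varphi_j(x)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We first bound the density of the law of $h(p)$, by the argument
behind Jensen's lemma on semiconvex functions \cite{Je88}. Let
$H(y)=\min_aF_a(y)+\frac L2|y|^2$, $h=h(p)$ and $h'=h(p')$. Since
$\nabla F_{a(p)}(h)+Lh=Lp$ and $M\le L$,
\[
  H(y)\le H(h)+Lp\cdot(y-h)+L|y-h|^2 .
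\]
The minimality of $h'$, and then that of $h$, give
\[
  H(y)\ge H(h')+Lp'\cdot(y-h')
  \ge H(h)+Lp\cdot(h'-h)+Lp'\cdot(y-h').
\]
Hence $(p'-p)\cdot(y-h')\le|y-h|^2$ for all $y$. With
$y=h+(p'-p)/2$, this yields $|p'-p|\le4|h'-h|$. Therefore the image
$\pi$ of the uniform probability on $B_j$ under $p\mapsto h(p)$ has a
density bounded by $4^d/|B_j|$. It is supported in
$\overline B(0,2r_j)$. Now
\[
  A_j=\zeta_j*\mathcal A,\qquad
  \mathcal A=\frac1{|B_j|}\int_{B_j}
  \nabla^2\Psi_{a(p)}(\cdot+h(p))\,\dd p\ge0,
\]
and \eqref{eq:lap} shows that
$\tr\mathcal A\le\int\mathfrak m(\cdot+h)\,\pi(\dd h)\le C_d\,\dd x$.
The bounds on $A_j$ follow. If $x\notin N_j^1$, then for each $p$ one
and the same piece of $\psi_{a(p)}(\cdot+h(p))$ is active on the whole
ball $B(x,\dist(x,Y_j))$, whose radius exceeds $\eps_j$. This gives the
last assertion.

(ii) Let $(a,h)=(a(p),h(p))$ and suppose that $y_0=x+h\in\Gamma_a$.
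Comparing $h$ with $h\pm k$, we find $\delta_k^2F_a(h)\ge-L|k|^2$, that
is,
\begin{equation}\label{eq:second}
  \int_\T\delta_k^2\Psi_a(x'+h)\,\tilde\rho(x')\,\dd x'\le12M|k|^2,
  \qquad k\in\R^d .
\end{equation}
The integrand is nonnegative by convexity. By (P2), $\Psi_a$ has two
subgradients $\xi,\xi'$ at $y_0$ with $|\xi-\xi'|\ge r_j/2$. Let
$|y-y_0|\le\sigma\le r_j$, and let $\xi''$ be a subgradient at $y$. By
(P1), $|\xi''-\xi|$ and $|\xi''-\xi'|$ are at most $23r_j$. We have
\begin{align*}
  \Psi_a(y+k)&\ge\Psi_a(y_0)+\xi\cdot(y-y_0+k),\\
  \Psi_a(y-k)&\ge\Psi_a(y_0)+\xi'\cdot(y-y_0-k),\\
  \Psi_a(y)&\le\Psi_a(y_0)+\xi''\cdot(y-y_0).
\end{align*}
For $k=100\sigma(\xi-\xi')/|\xi-\xi'|$, it follows that
$\delta_k^2\Psi_a(y)\ge50\sigma r_j-46\sigma r_j$. Then
\eqref{eq:second} gives
$\tilde\rho(B(x,\sigma))\le3\cdot10^4M\sigma/r_j$. This bound is trivial
for $\sigma>r_j$. Since
$\rho(B(x,\sigma))\le\tilde\rho(B(x,2\sigma))$ for $\sigma\ge\eps_j$, we
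obtain (ii) on a dense subset of $Y_j$, hence on $Y_j$ by continuity.

(iii) Here $j\ge1$, and $\dist(x+h,a)\ge3r_j$ for some minimizer
$(a,h)$. Pick $z\in Z_j$ with $|z-x-h|\le r_j$. Adding $z$ to $a$ does
not increase $\psi_a$ anywhere. On $B(x+h,r_j/2)$, it decreases $\psi_a$
by at least $\frac12(\frac{25}4-\frac94)r_j^2=2r_j^2$. The cost
increases by $\kappa r_j^2$, so minimality gives
$\tilde\rho(B(x,r_j/2))\le\kappa/2$. We conclude since
$\eps_j\le r_j/4$.

(iv) Let $(a,h)$ be a minimizer and $z\in a$. Removing $z$ saves
$\kappa r_j^2$. It increases $\psi_a$ by at most $\frac92r_j^2$, and
only on $B(z,3r_j)$. Hence $\tilde\rho(B(z-h,3r_j))\ge2\kappa/9$. If
$\rho(B(x,8r_j))\le\kappa/5$, this forces $|z-h-x|\ge4r_j$. Thus, for
every $p$, only the zero piece of $\psi_{a(p)}(\cdot+h(p))$ is active on
$B(x,r_j)$.
\end{proof}

\subsection{Summation over the scales: proof of
Proposition~\ref{prop:G}}\label{sec:sum}

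Set
\[
  G=\sum_{j\ge0}\theta^{2j}G_j,\qquad
  \varphi=\sum_{j\ge0}\theta^{2j}\varphi_j,\qquad
  \lambda=\sum_{j\ge0}\theta^{2j}\le2 .
\]
Since $\rho\in L^1$, Lemma~\ref{lem:scale}(iv) shows that $\varphi_j=0$
for large $j$. So $\varphi$ is smooth. Properties \eqref{eq:Gclose},
\eqref{eq:touch} and \eqref{eq:grad} follow from
\eqref{eq:touchj}--\eqref{eq:Gj}. It remains to prove \eqref{eq:static}.
As $\nabla^2\varphi=\lambda\,\mathrm{Id}-\sum_j\theta^{2j}A_j$,
\begin{equation}\label{eq:split}
  V_\varphi(v)=2\lambda\En(v)-\sum_{j\ge0}\theta^{2j}\Q_j,
\end{equation}
where
\[
  \Q_j=\int A_j(\nabla v,\nabla\bar v)
  -\frac14\int(\Delta\tr A_j)\,\rho-\frac2{d+2}\int(\tr A_j)|v|^q .
\]
By Lemma~\ref{lem:scale}(i),
\begin{equation}\label{eq:Qj}
  \Q_j\ge\int\omega_j|\nabla v|^2-\frac{C_d}{\eps_j^2}\rho(N_j^1)
  -C_d\int_{N_j^2}|v|^q-2\int_{\T\setminus N_j^2}\omega_j|v|^q .
\end{equation}

\emph{Choice of $\theta$.} We fix $\theta\le1/8$ such that
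$9K\theta\le\kappa/5$. If $x\in N_j^3$, then (ii) gives
\[
  \rho(B(x,8r_{j+1}))\le K(8\theta+3\delta)\le\kappa/5 .
\]
So (iv) applies at $x$, at every level $k>j$. Since $r_k>3\eps_k$, we
infer that
\begin{equation}\label{eq:disjoint}
  \text{the sets $N_j^3$ are pairwise disjoint, and }
  \omega_{j+1}=1\text{ on }N_j^3 .
\end{equation}

\emph{The region close to $Y_j$.} For $x\in N_j^2$, (ii) gives
$\rho(B(x,\eps_j))\le3K\delta$. We apply Lemma~\ref{lem:GN} with
$\ell\equiv\eps_j$ and $X=N_j^2$. With the constant $C_d$ of
\eqref{eq:Qj}, we fix $\delta\le\theta/4$ so small that
$C_dC_0(3K\delta)^{2/d}\le\theta^2/4$. This is possible because neither
$K$ nor the bound on $\tr A_j$ depends on $\delta$. In view of
\eqref{eq:disjoint},
\begin{equation}\label{eq:near}
  C_d\int_{N_j^2}|v|^q\le\frac{\theta^2}4\int\omega_{j+1}|\nabla v|^2
  +\frac1{\eps_j^2}\rho(N_j^3).
\end{equation}

\emph{The isotropic region.} Let
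\[
  \ell(x)=\max\{\sigma\le r:\rho(B(x,\sigma))\le\kappa\}.
\]
This function is positive and $1$-Lipschitz. By (iii), $\ell\ge r_j/4$
on $\{\omega_j>0\}$. For $0<\alpha<1$, the set
$O_\alpha=\{\omega_j>\alpha\}$ is a union of connected components of
$\T\setminus N_j^1$. Hence
\[
  \chi_\alpha=\mathbf 1_{O_\alpha}
  \min\big(1,\eps_j^{-1}\dist(\cdot,N_j^1)\big)
\]
is Lipschitz continuous. It equals one on $O_\alpha\setminus N_j^2$, and
$|\nabla\chi_\alpha|\le\eps_j^{-1}\mathbf 1_{N_j^2}$. Apply
Lemma~\ref{lem:GN} to $\chi_\alpha v$, with $X=\T$ and $m=\kappa$:
\[
  \int_{O_\alpha\setminus N_j^2}|v|^q\le
  \frac18\int_{O_\alpha}\big(|\nabla v|^2+\ell^{-2}\rho\big)
  +\frac1{8\eps_j^2}\rho(N_j^2).
\]
Integrating in $\alpha\in(0,1)$, we find
\begin{equation}\label{eq:far}
  2\int_{\T\setminus N_j^2}\omega_j|v|^q\le
  \frac14\int\omega_j|\nabla v|^2
  +\int_{\{r_j\le4\ell\}}\ell^{-2}\rho+\frac1{\eps_j^2}\rho(N_j^2).
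\end{equation}

\emph{Conclusion.} We insert \eqref{eq:near} and \eqref{eq:far} into
\eqref{eq:Qj}, multiply by $\theta^{2j}=r_j^2/r^2$, and sum. By
\eqref{eq:disjoint}, and by summing a geometric series,
\[
  \sum_j\frac{\theta^{2j}}{\eps_j^2}\rho(N_j^3)\le\frac M{\delta^2r^2},
  \qquad
  \sum_{j:\,r_j\le4\ell(x)}\frac{\theta^{2j}}{\ell(x)^2}\le\frac{32}{r^2}.
\]
Therefore
\[
  \sum_j\theta^{2j}\Q_j\ge
  \frac12\sum_j\theta^{2j}\int\omega_j|\nabla v|^2-\frac C{r^2}.
\]
Finally, $8r_1\le r$, so (iv) shows that $\omega_1(x)=1$ whenever
$\rho(B(x,r))\le2\eta$. Thus $\int\omega_1|\nabla v|^2\ge D_r(v)$, and
\eqref{eq:split} yields \eqref{eq:static} with $c=\theta^2/2$.\qed

\section{Continuity in Kantorovich distance}\label{sec:W1}

In this section, $u$ is a solution on $[0,T)$ with mass $M$ and energy
at most $E$. We use Proposition~\ref{prop:G} on time intervals of length
comparable to $r^2$.

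\subsection{Estimates at the parabolic scale}

\begin{lemma}\label{lem:parabolic}
There exists $C=C(\Omega,M,E)$ such that the following holds. If
$\tau=r^2\le r_*^2$ and $[t-\tau,t+\tau]\subset[0,T)$, then
\begin{equation}\label{eq:D}
  \int_{-\tau}^\tau(\tau-|s|)\,D_r(u(t+s))\,\dd s\le C\tau,
\end{equation}
and for every $1$-Lipschitz function $f$ on $\T$,
\begin{equation}\label{eq:zyg}
  \Big|\delta_\tau^2\Big(\int f\rho\Big)(t)\Big|\le C\sqrt\tau .
\end{equation}
\end{lemma}

\begin{proof}
We first build a corrector which gives the boundary term the right sign.
Let $\mathsf d$ be the signed distance to $\partial\Omega$, positive
outside $\Omega$. Let $\beta\in C_c^\infty(\R)$ satisfy
$\beta'(0)=1=\max|\beta'|$. Set
\[
  b=7R_0r^2\beta\Big(\frac{\mathsf d}{R_0r}\Big),
\]
and $b=0$ if $\Omega=\T$. We choose $R_0$ large, and then $r_*$ small
depending on $\Omega$. Then $b$ is smooth, and
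\[
  |b|\le Cr^2,\qquad|\nabla b|\le7r,\qquad|\nabla^2b|\le\frac14,
  \qquad\partial_\nu b=7r\ \text{ on }\partial\Omega .
\]
Mollifying $f$ at a scale $C_dr$, we get a smooth function $f_r$ with
$|\nabla f_r|\le1$, $r|\nabla^2f_r|\le1/4$ and $|f-f_r|\le C_dr$. The
function $\Phi=b+rf_r$ satisfies \eqref{eq:Phi}, and
$\partial_\nu\Phi\ge6r$ on $\partial\Omega$.

Let $G$ be given by Proposition~\ref{prop:G}. The function
$g(t)=G(\rho(t))$ is continuous. Fix $t_1\in(0,T)$, and let $\varphi$ be
the weight associated with $u(t_1)$. By \eqref{eq:grad},
$\partial_\nu\varphi\ge0$. By \eqref{eq:touch},
$\delta_\sigma^2g(t_1)\le\delta_\sigma^2(\int\varphi\rho)(t_1)$ for
small $\sigma$. Lemma~\ref{lem:virial} and \eqref{eq:static} then give
\[
  \limsup_{\sigma\to0}\frac{\delta_\sigma^2g(t_1)}{\sigma^2}
  \le V_\varphi(u(t_1))\le4E+\frac C{r^2}-cD_r(u(t_1)).
\]
The right hand side is continuous in $t_1$, so Lemma~\ref{lem:Schwarz}
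applies. By \eqref{eq:Gclose} and the bounds on $b$ and $f-f_r$, we have
$|g-r\int f\rho|\le Cr^2$. As $\tau=r^2\le1$, we conclude that
\[
  r\,\delta_\tau^2\Big(\int f\rho\Big)(t)
  +c\int_{-\tau}^\tau(\tau-|s|)\,D_r(u(t+s))\,\dd s\le C\tau .
\]
The choice $f=0$ gives \eqref{eq:D}. Applying the inequality to $f$ and
to $-f$ gives \eqref{eq:zyg}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:W1}}

Let $f$ be $1$-Lipschitz, and $y(t)=\int f\rho(t)$. The oscillation of
$y$ is at most $M\operatorname{diam}\Omega$, so \eqref{eq:zyg} also
holds for $\tau>r_*^2$. Let $t<t'=t+\tau<T$, and suppose first that
$t\le T/2$. Let $n$ be the largest integer such that $t+2^n\tau<T$. Then
$2^{-n}\le4\tau/T$. The increments $e_k=y(t+2^k\tau)-y(t)$ satisfy
$|e_{k+1}-2e_k|\le C(2^k\tau)^{1/2}$ for $0\le k<n$, by \eqref{eq:zyg}.
Hence
\[
  |e_0|\le2^{-n}|e_n|+\sum_{k=0}^{n-1}2^{-k-1}|e_{k+1}-2e_k|
  \le C\frac\tau T+C\sqrt\tau .
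\]
If $t>T/2$, we argue in the same way, going backward from $t'$. Since
$\tau/T\le\sqrt{\tau/T}$, the theorem follows.\qed

\section{Compactness below the mass of the ground state}\label{sec:MR}

From now on, constants may depend on $u$. By Theorem~\ref{theo:W1},
there is a nonnegative measure $\mu$ on $\overline\Omega$, of mass $M$,
such that
\begin{equation}\label{eq:mu}
  W_1(\rho(t),\mu)\le C\sqrt{T-t}.
\end{equation}
We introduce the finite set and the time intervals
\[
  S=\{x:\mu(\{x\})\ge M_Q\},\qquad I_\tau=[T-2\tau,T-\tau].
\]

\subsection{A scale invariant bound}

\begin{lemma}\label{lem:local}
Let $\K\subset\T\setminus S$ be compact. There exist $C,\tau_0>0$ such
that
\[
  \int_{I_\tau}\int_\K\big(|\nabla u|^2+|u|^q\big)\dd x\,\dd t\le C,
  \qquad0<\tau\le\tau_0 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:GN} with a fixed radius, and by compactness, it is
enough to bound the gradient near each
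$x_0\in\overline\Omega\setminus S$. Choose $\sigma_0\le r_*$ such that
\begin{equation}\label{eq:sigma0}
  \mu\big(\overline B(x_0,2\sigma_0)\big)<M_Q,\qquad
  \mu\big(\overline B(x_0,2\sigma_0)\setminus\{x_0\}\big)\le\eta/4 .
\end{equation}
Let $\tau=r^2$ be small. We only consider times $t\in[T-3\tau,T)$.

Let $\Lambda\ge2$ and $\Lambda r\le|x-x_0|\le\sigma_0$. Testing
\eqref{eq:mu} with $(\Lambda r-|\cdot-x|)_+$, which vanishes at $x_0$,
we obtain
\[
  (\Lambda-1)\,r\int_{B(x,r)}\rho(t)\le\Lambda r\eta/4+Cr .
\]
We fix $\Lambda$, independent of $r$, so large that this implies
$\int_{B(x,r)}\rho(t)\le\eta$. Then
\begin{equation}\label{eq:annulus}
  \int_{\Lambda r\le|x-x_0|\le\sigma_0}|\nabla u(t)|^2\le D_r(u(t)).
\end{equation}

It remains to treat the ball $B(x_0,\Lambda r)$. Let $R=2\Lambda r$. Set
$z=x_0$ if $x_0\in\Omega$, and $z=x_0+r\nu(x_0)$ if
$x_0\in\partial\Omega$. Let $\phi(x)=R^2\phi_1(|x-z|/R)$, where $\phi_1$
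is smooth and nondecreasing, equal to $s^2/2$ on $[0,2]$, and constant
on $[3,\infty)$. For small $r$ we have $\partial_\nu\phi\le0$ on
$\partial\Omega$. This is clear if $x_0\in\Omega$. Otherwise it follows
from
\[
  (x-z)\cdot\nu(x)=-r+O(r^2),\qquad x\in\partial\Omega\cap B(z,3R).
\]
So Lemma~\ref{lem:virial} applies to $-\phi$.

Let $0\le\chi\le1$ be equal to one on $B(z,2R)$ and supported in
$B(z,3R)$, with $|\nabla\chi|\le C/R$. The integrands of $V_\phi(u)$ and
$2\En(\chi u)$ agree outside the annulus $2R\le|x-z|\le3R$. On this
annulus we estimate $|u|^q$ by Lemma~\ref{lem:GN}, with $\ell\equiv r$.
Together with \eqref{eq:annulus}, this gives
\[
  V_\phi(u(t))\ge2\En(\chi u(t))-CD_r(u(t))-Cr^{-2}.
\]
By \eqref{eq:sigma0}, for $t$ close to $T$ the mass of $\chi u(t)$ is
bounded by a constant smaller than $M_Q$. Since $\chi u(t)$, extended by
zero, lies in $H^1(\R^d)$, \eqref{eq:Wein} yields
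$2\En(\chi u(t))\ge c\int_{B(x_0,\Lambda r)}|\nabla u(t)|^2$. We have
shown that
\[
  c\int_{B(x_0,\sigma_0)}|\nabla u(t)|^2\le
  V_\phi(u(t))+CD_r(u(t))+Cr^{-2}.
\]
We integrate this against $(\tau-|t-t_1|)_+$, where $t_1=T-3\tau/2$. By
Lemma~\ref{lem:virial} for $-\phi$, the first term contributes at most
$\delta_\tau^2(\int\phi\rho)(t_1)\le C\tau$. The other two contribute at
most $C\tau$, by \eqref{eq:D}. The weight is at least $\tau/2$ on
$I_\tau$, and the lemma follows.
\end{proof}

By H\"older's inequality on the intervals $I_{2^{-k}\tau_0}$ and
summation in $k$, we infer
\begin{equation}\label{eq:L1}
  \int_0^T\Big(\|\nabla u(t)\|_{L^2(\K)}
  +\|u(t)\|_{L^q(\K)}^{q-1}\Big)\dd t<\infty .
\end{equation}
The equation then shows that $\int u(t)\bar f$ converges as $t\to T$,
for every $f\in C_c^\infty(\Omega\setminus S)$. Hence $u(t)$ has a weak
limit $u^*$ in $L^2(\Omega)$.

\subsection{Vanishing of the rescaled solutions}

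We fix $\chi\in C_c^\infty(\T\setminus S)$ with $0\le\chi\le1$, and a
compact set $\K\subset\T\setminus S$ whose interior contains
$\supp\chi$. Let
\[
  w=\chi u,\qquad
  \mathcal T_\Lambda=\Big\{t<T:(T-t)\int_\K|\nabla u(t)|^2\le\Lambda\Big\}.
\]
By Lemma~\ref{lem:local} and Chebyshev's inequality,
\begin{equation}\label{eq:bad}
  |I_\tau\setminus\mathcal T_\Lambda|\le C\tau/\Lambda,
  \qquad\tau\le\tau_0 .
\end{equation}

\begin{lemma}\label{lem:vanish}
For each $\Lambda>0$, we have $(T-t)\|w(t)\|_{L^q}^q\to0$ as $t\to T$ in
$\mathcal T_\Lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:GN} with $\ell\equiv\sqrt{T-t}$, it suffices to show
that
\[
  \sup_x\int_{B(x,\sqrt{T-t})}|w(t)|^2\to0
  \quad\text{as }t\to T\text{ in }\mathcal T_\Lambda .
\]
So let $\tau_n\to0$ with $T-\tau_n\in\mathcal T_\Lambda$, and let
$x_n\in\overline\Omega\cap\supp\chi$. Setting $u(T)=u^*$, define
\[
  u_n(s,y)=\tau_n^{d/4}u\big(T+\tau_ns,\,x_n+\sqrt{\tau_n}\,y\big),
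  \qquad-1\le s\le0 .
\]
It is enough to prove that $u_n(-1)\to0$ in $L^2_{\rm loc}(\R^d)$ along
a subsequence.

We may assume that $x_n\to x_*$, and that the sets
$(\Omega-x_n)/\sqrt{\tau_n}$ converge locally to $\Omega_\infty$, which
is $\R^d$ or a half-space. The bound of Lemma~\ref{lem:local} is
invariant under the scaling. Hence for every ball $B$, and for $n$ large
depending on $B$,
\begin{equation}\label{eq:un}
  \sup_s\|u_n(s)\|_{L^2(B)}+\|\nabla u_n(-1)\|_{L^2(B)}
  +\sup_{0<\sigma\le1/2}\int_{-2\sigma}^{-\sigma}\!\int_B
  \big(|\nabla u_n|^2+|u_n|^q\big)\le C,
\end{equation}
with $C$ independent of $B$. H\"older's inequality and a dyadic
summation give
$\int_s^{s'}\|u_n\|_{L^q(B)}^{q-1}\le C|s'-s|^{1/q}$ for
$-1\le s<s'\le0$. Therefore, for $f\in C_c^\infty(\Omega_\infty)$ and
large $n$, the equation implies
\[
  \Big|\int\big(u_n(s')-u_n(s)\big)\bar f\Big|\le C_f|s'-s|^{1/q},
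  \qquad-1\le s<s'\le0 .
\]
After extraction, $u_n(s)\rightharpoonup U(s)$ in $L^2_{\rm loc}(\R^d)$
for every $s\in[-1,0]$. The limit $U$ is weakly continuous from $[-1,0]$
to $L^2(\R^d)$, and vanishes outside $\Omega_\infty$. Since
$u^*\in L^2$, we have $u_n(0)\to0$ in $L^2_{\rm loc}$. Together with
\eqref{eq:mu} and \eqref{eq:un}, this gives
\begin{equation}\label{eq:U}
  U(0)=0,\qquad U(-1)\in H^1_0(\Omega_\infty),\qquad
  \|U(-1)\|_{L^2}^2\le\mu(\{x_*\})<M_Q .
\end{equation}

By \eqref{eq:un}, $U$ belongs to $L^2_sH_0^1(\Omega_\infty)$ and to
$L^q_{s,y}$ on $[-1,-\eps]$, for every $\eps>0$. The Aubin--Lions lemma
shows that $u_n\to U$ in $L^2_{\rm loc}((-1,0)\times\Omega_\infty)$. In
view of the $L^q$ bound, $U$ solves \eqref{eq:NLS} in $\Omega_\infty$.

Let $\tilde U=U$ if $\Omega_\infty=\R^d$, and let $\tilde U$ be the odd
extension of $U$ otherwise. Then $\tilde U$ solves \eqref{eq:NLS} on
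$\R^d$. Consider the $H^1$ solution with initial value $\tilde U(-1)$.
In the half-space case it is odd by uniqueness. In both cases, the mass
and the energy of its restriction to $\Omega_\infty$ are conserved. By
\eqref{eq:U} and \eqref{eq:Wein}, applied to this restriction extended
by zero, the solution is bounded in $H^1$, hence global. By
Proposition~\ref{prop:cauchy} it coincides with $\tilde U$ on $[-1,0)$,
and then at $s=0$ by weak continuity. Conservation of mass gives
$\|U(-1)\|_{L^2}=\|U(0)\|_{L^2}=0$. Since $u_n(-1)$ is bounded in
$H^1_{\rm loc}$, Rellich's theorem completes the proof.
\end{proof}

\subsection{Conclusion: proof of Theorem~\ref{theo:MR}}

We show that $w(t)\to w^*=\chi u^*$ strongly in $L^2$. As in the
argument of Tsutsumi and Yajima \cite{TY84}, the critical frequency is
$(T-t)^{-1/2}$. Lemma~\ref{lem:vanish} will show that the flux of mass
through this frequency is negligible. We have
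\[
  i\partial_tw+\frac12\Delta w=-|u|^{4/d}w+\mathcal R,\qquad
  \mathcal R=\nabla\chi\cdot\nabla u+\frac12(\Delta\chi)u,
\]
and $\mathcal R\in L^1((0,T);L^2)$ by \eqref{eq:L1}. For $0<\sigma\le1$,
use the Dirichlet heat semigroup to define
\[
  w_\sigma=e^{\sigma\Delta}w,\qquad
  m_\sigma(t)=\|w(t)\|_{L^2}^2-\int w(t)\bar w_\sigma(t).
\]
The spectral theorem gives
$0\le m_\sigma(t)\le\sigma\|\nabla w(t)\|_{L^2}^2$. Since
$e^{\sigma\Delta}$ is self-adjoint and commutes with $\Delta$,
\begin{equation}\label{eq:flux}
  |m_\sigma'(t)|\le C\|\mathcal R(t)\|_{L^2}
  +2\|u(t)\|_{L^q(\K)}^{q-1}\|w_\sigma(t)\|_{L^q}.
\end{equation}
The standard heat kernel bounds yield
\[
  \|w_\sigma(t)\|_{L^q}^q\le\min\big(\|w(t)\|_{L^q}^q,\ C/\sigma\big).
\]
For $k\in\mathbb Z$, let
$\gamma_k(\sigma)=\|w_\sigma\|_{L^q(I_{2^k\sigma}\times\Omega)}$. The
second bound gives $\gamma_k(\sigma)^q\le C2^k$. Next, use the first
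bound and Lemma~\ref{lem:vanish} on $\mathcal T_\Lambda$, and the second
bound and \eqref{eq:bad} on its complement. We find
$\limsup_{\sigma\to0}\gamma_k(\sigma)^q\le C2^k/\Lambda$ for every
$\Lambda$, so $\gamma_k(\sigma)\to0$. By dominated convergence, for each
fixed $n$,
\begin{equation}\label{eq:gamma}
  \sum_{k\le n}\gamma_k(\sigma)\to0\quad\text{as }\sigma\to0 .
\end{equation}

Fix $n$, and let $2^n\sigma\le\tau_0$. By Lemma~\ref{lem:local}, there
exists $t_\sigma\in I_{2^n\sigma}$ such that
$\|\nabla w(t_\sigma)\|_{L^2}^2\le C/(2^n\sigma)$. We integrate
\eqref{eq:flux} from $t_\sigma$, and use H\"older's inequality and
Lemma~\ref{lem:local} on each interval $I_{2^k\sigma}$, $k\le n$:
\[
  \sup_{t_\sigma\le t<T}m_\sigma(t)\le C2^{-n}
  +C\int_{t_\sigma}^T\|\mathcal R(t)\|_{L^2}\dd t
  +C\sum_{k\le n}\gamma_k(\sigma).
\]
Here $C$ is independent of $n$ and $\sigma$. On the other hand,
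$e^{\sigma\Delta}$ is a compact contraction of $L^2(\Omega)$, and
$w(t)\rightharpoonup w^*$. Hence
\[
  \limsup_{t\to T}\|w(t)\|_{L^2}^2\le\|w^*\|_{L^2}^2
  +\limsup_{t\to T}m_\sigma(t).
\]
We let $\sigma\to0$, using \eqref{eq:gamma}, and then $n\to\infty$. This
gives $\limsup_{t\to T}\|w(t)\|_{L^2}\le\|w^*\|_{L^2}$, so the
convergence is strong.

Since $\chi$ is arbitrary, $u(t)\to u^*$ in $L^2$ away from any
neighborhood of $S$. Therefore
\[
  \mu=|u^*|^2+\sum_{x\in S}\mu(\{x\})\,\delta_x ,
\]
and $\#S\le M/M_Q$ by the definition of $S$. Estimate \eqref{eq:rate} is
then \eqref{eq:mu}, and the bound on the gradient is
Lemma~\ref{lem:local}.

It remains to check that $S$ is not empty. Otherwise $u$ would extend
continuously to $[0,T]$ with values in $L^2$. There would then exist
$r\in(0,r_*]$ such that $\int_{B(x,r)}\rho(t)\le\kappa$ for all $x$ and
$t$. Lemma~\ref{lem:GN} would give
\[
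  E\ge\En(u(t))\ge\frac14\|\nabla u(t)\|_{L^2}^2-\frac M{r^2},
\]
which contradicts the unboundedness of $\|\nabla u(t)\|_{L^2}$.\qed

\end{document}
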